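\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\RR{{\mathbb R}}
\def\vep{\varepsilon}

\title{Entropy along invariant foliations without expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the entropy of a map along an invariant foliation whose leaves need not be
expanded. When the map is $C^r$ along the leaves, $r>1$, we show that this entropy, plus
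$1/(r-1)$ times the sum of the positive Lyapunov exponents along the leaves, is upper
semi-continuous in the map, the foliation and the measure. The constant is optimal for every
$r$ and every leaf dimension. A companion estimate, valid also for $r=1$, contains the
theorem of J.~Yang on expanding foliations.

For the foliation with a single leaf we obtain Burguet's conjectured bound on the jumps of
the metric entropy, and the bound on the symbolic extension entropy conjectured by
Downarowicz and Newhouse, for all $r>1$ and in all dimensions. In arbitrary dimension these
were known for $r\le 2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

Let $f$ be a $C^1$ map of a closed Riemannian manifold $M$ of dimension $d$. A continuous
foliation $\cF$ with $C^1$ leaves is \emph{invariant} if $f$ sends each leaf into a leaf.
Strong unstable foliations are invariant and expanding. Center foliations, the fibers of a
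skew product, and the \emph{trivial foliation}, whose only leaf is $M$, are in general not
expanding.

To an invariant probability $\mu$ we attach its \emph{partial entropy} $h_\mu(f,\cF)$, defined
in Section~\ref{ss.entropy}, and the integral $\Lambda^+_\mu(f,\cF)$ of the sum of its
positive Lyapunov exponents along $T\cF$. For the trivial foliation we omit $\cF$; then
$h_\mu(f)$ is the metric entropy. We write $(f_n,\cF_n,\mu_n)\to(f,\cF,\mu)$ when $\cF_n$ and
$\mu_n$ are $f_n$-invariant, $f_n\to f$ in the $C^1$ topology, $\cF_n\to\cF$ as in
Definition~\ref{d.convergence}, and $\mu_n\to\mu$ in the weak* topology.

J.~Yang \cite[Theorem A]{Ya} proved that the partial entropy of diffeomorphisms is upper
semi-continuous under this convergence if the foliations are expanding; see also Hu, Hua and
Wu \cite{HHW}. Without expansion the statement is false in every finite class of
differentiability \cite{Mi}. Our first theorem gives the sharp correction. Its regularity
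hypothesis (Definition~\ref{d.bounded}) is satisfied when the maps and the plaques of the
foliations are bounded in $C^r$. No transverse smoothness of the foliations is required.

\begin{main}\label{main.A}
Let $(f_n,\cF_n,\mu_n)\to(f,\cF,\mu)$, and suppose that the sequence is $C^r$-bounded along
the leaves for some real $r>1$. Then
$$
\limsup_{n\to\infty}\Big(h_{\mu_n}(f_n,\cF_n)+\frac{\Lambda^+_{\mu_n}(f_n,\cF_n)}{r-1}\Big)
\le h_\mu(f,\cF)+\frac{\Lambda^+_\mu(f,\cF)}{r-1}.
$$
For no $r>1$ and no leaf dimension can $1/(r-1)$ be replaced by a smaller constant.
\end{main}

Thus the entropy can jump down in the limit only if the exponents jump up, by at least $r-1$
times as much. The next theorem involves only the limit system, and includes the $C^1$ case.
For a diffeomorphism we put $\Lambda^-_\mu(f,\cF)=\Lambda^+_\mu(f^{-1},\cF)$.

\begin{main}\label{main.B}
Let $(f_n,\cF_n,\mu_n)\to(f,\cF,\mu)$ and $r\ge1$. If $r>1$, suppose that the sequence is
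$C^r$-bounded along the leaves. Then
$$
\limsup_{n\to\infty}h_{\mu_n}(f_n,\cF_n)\le h_\mu(f,\cF)+\frac1r\Lambda^+_\mu(f,\cF).
$$
If $f$ is a diffeomorphism, the same holds with $\Lambda^-_\mu$ in place of $\Lambda^+_\mu$.
\end{main}

An expanding foliation has $\Lambda^-_\mu=0$, so the case $r=1$ contains Yang's theorem.

The closest earlier results concern the trivial foliation. By the work of Yomdin \cite{Yo},
Newhouse \cite{Ne} and Buzzi \cite{Bz}, the jumps of the entropy of a $C^r$ map are at most
$dR(f)/r$, where $R(f)=\lim\frac1n\log^+\sup_x\|Df^n(x)\|$; see \cite{BLT} for a recent
refinement. Bounds by the jump of the exponents were found by Downarowicz and Maass \cite{DM}
in dimension one, by Burguet \cite{Bu1,Bu2} on surfaces, and by Burguet and Liao \cite{BL} for
diffeomorphisms in dimension three. Burguet \cite[Conjecture 1]{Bu1} conjectured that, for
$C^r$ maps in any dimension,
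\begin{equation}\label{eq.burguet}
\limsup_{n\to\infty} h_{\mu_n}(f)-h_\mu(f)\le
\frac1{r-1}\limsup_{n\to\infty}\big(\Lambda^+_\mu(f)-\Lambda^+_{\mu_n}(f)\big).
\end{equation}
Luo and D.~Yang \cite{LY} recently proved this for $1<r\le2$, allowing the map to vary. For
smoother maps their theorem gives the constant $1$. Theorem~\ref{main.A} implies
\eqref{eq.burguet} for all $r>1$. To our knowledge this is new for $r>2$ in arbitrary
dimension, and the inequality along general foliations is new for every $r>1$.

In another direction, Liao, Tao, Tong and J.~Yang \cite{LTTY} bound the jumps of the entropy
along Pesin unstable laminations of $C^{1+\alpha}$ diffeomorphisms, with a constant that
depends on a gap in the Lyapunov spectrum. Our theorems need no gap, but they do not cover
intermediate Pesin laminations, which are in general only measurable.

\subsection{Uniform approximation and symbolic extensions}
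The heart of the paper is a comparison between the partial entropy and the entropy
$h_\mu(f,\cF,\cA)$ seen by a finite partition $\cA$. Let $l=\dim\cF$ and
$$
\phi_q(x)=\max_{0\le k\le l}\log\big\|\wedge^k(Df^q|_{T_x\cF})\big\|.
$$

\begin{main}\label{main.C}
Suppose that $f$ is $C^r$ along the leaves of $\cF$, $r>1$. Given $q\ge1$ and $\vep>0$ there
is $\delta>0$ such that, for every invariant probability $\mu$ and every finite Borel
partition $\cA$ with $\diam\cA<\delta$,
$$
h_\mu(f,\cF)\le h_\mu(f,\cF,\cA)+
\frac1{r-1}\Big(\frac1q\int\phi_q\,d\mu-\Lambda^+_\mu(f,\cF)\Big)+\vep .
$$
The same $\delta$ serves all large $n$ in a convergent sequence $(f_n,\cF_n)$ that is
$C^r$-bounded along the leaves.
\end{main}

A \emph{symbolic extension} of $f$ is a subshift on a finite alphabet having $f$ as a
topological factor. The infimum of the topological entropies of these extensions is denoted by
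$h_{\rm sex}(f)$.

\begin{maincor}\label{main.D}
Every $C^r$ map $f$ of $M$, $r>1$, has a symbolic extension in which the largest entropy of a
lift of each invariant probability $\mu$ is $h_\mu(f)+\Lambda^+_\mu(f)/(r-1)$. In particular
$$
h_{\rm sex}(f)\le h_{\rm top}(f)+\frac{d\,R(f)}{r-1}\le\frac{r}{r-1}\,d\,R(f).
$$
\end{maincor}

The last bound is Conjecture 1.2 of Downarowicz and Newhouse \cite{DN}. The existence of
symbolic extensions in all dimensions, and the case $r\le2$, are due to Luo and D.~Yang
\cite{LY}.

\subsection{Maximizing measures and the entropy formula}
In \cite{Ya}, semi-continuity is used to show that the entropy formula along the unstable
foliation passes to limits. Item (2) below is the form this takes without expansion.

\begin{maincor}\label{main.E}
Let $(f_n,\cF_n,\mu_n)\to(f,\cF,\mu)$.
\begin{enumerate}
\item If the sequence is $C^r$-bounded along the leaves for every $r$, then
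$\limsup h_{\mu_n}(f_n,\cF_n)\le h_\mu(f,\cF)$. In particular, a map that is $C^\infty$ along
the leaves of an invariant foliation has a measure of maximal partial entropy.
\item If it is $C^r$-bounded along the leaves for some $r>1$, and
$h_{\mu_n}(f_n,\cF_n)=\Lambda^+_{\mu_n}(f_n,\cF_n)$ for all $n$, then
$$
\Lambda^+_\mu(f,\cF)-h_\mu(f,\cF)\le
\frac r{r-1}\Big(\Lambda^+_\mu(f,\cF)-\limsup_{n\to\infty}\Lambda^+_{\mu_n}(f_n,\cF_n)\Big).
$$
\end{enumerate}
\end{maincor}

Here is the idea behind Theorem~\ref{main.C}. As in \cite{LY}, we measure the number of
directions in which nearby orbits can separate by counting the small singular values of the
linearized orbit equation, and we control these by a determinant. At scale $\rho$ a linear
approximation can resolve singular values only down to $\rho$, however smooth the map is. To
reach $\rho^{r-1}$ we use Taylor polynomials, following Yomdin \cite{Yo}. Orbit segments then
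lie near an algebraic set, in a space whose dimension grows with the length of the segment.
There are two new ingredients. One is a covering estimate for such sets, with explicit
dependence on the dimension (Proposition~\ref{p.algebraic}). The other is a choice of scales
and of observation times that makes the algebraic constants summable over infinitely many
changes of scale.

\medskip
\noindent{\bf Outline of the work}.
Section~\ref{s.prelim} sets up the partial entropy and the linear algebra. The coverings are
built in Section~\ref{s.coverings}, and Section~\ref{s.approx} derives from them
Theorem~\ref{main.C} and the inequalities of Theorems~\ref{main.A} and~\ref{main.B}. The
corollaries and the optimality of the constant are treated in Section~\ref{s.consequences}.
The appendix proves the algebraic estimate.

\section{Preliminary}\label{s.prelim}

\subsection{Convergence of foliations}
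Let $D^k$ be the closed unit ball of $\RR^k$. A foliation of dimension $1\le l\le d$ is
presented by finitely many \emph{boxes}. These are topological embeddings
$\Phi_i:D^{d-l}\times D^l\to M$, the interiors of whose images cover $M$, such that each
$\Phi_i(z,\cdot)$ is a $C^1$ embedding onto a \emph{plaque} of a leaf and depends continuously
on $z$ in the $C^1$ topology.

\begin{definition}\label{d.convergence}
We write $\cF_n\to\cF$ if there are boxes $\Phi_i^n$ of $\cF_n$ and $\Phi_i$ of $\cF$, indexed
by one finite set, such that $\Phi^n_i(z,\cdot)\to\Phi_i(z,\cdot)$ in the $C^1$ topology,
uniformly in $z$.
\end{definition}

This is the convergence of \cite{Ya}, with the uniformity in $z$ made explicit. Consider a
convergent sequence $(f_n,\cF_n)$; a single pair counts as a constant sequence. We call a
constant \emph{uniform} if it serves the limit and all but finitely many terms, and we let
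$(f,\cF)$ stand for any one of these pairs.

Let $\dist_\cF$ be the distance along the leaves, infinite between different leaves. The
plaques form a compact family of $C^1$ embeddings, and the covers by boxes have a common
Lebesgue number. Hence there are uniform constants $L\ge2$, $0<\rho_*<1$ and
$0<\delta_*<\rho_*/L^2$ with the following properties.
\begin{itemize}
\item[(F1)] $\|Df\|\le L$. For each $x$, some plaque contains the leafwise ball of radius
$\rho_*$ about $x$. Translating its parameter gives an $L$-bi-Lipschitz chart $\psi_x$ of the
leaf with $\psi_x(0)=x$.
\item[(F2)] If $\diam A<\delta_*$, the $\rho_*$-neighborhood of $A$ lies in a box, whose index
can be taken independent of $n$. Two points $x,y\in A$ belong to the same plaque of this box
if and only if $\dist_\cF(x,y)<\rho_*$, and in that case $\dist_\cF(x,y)\le L\dist(x,y)$.
\end{itemize}
Near the origin of $\RR^l$ put $F^p_x=\psi_{f^p(x)}^{-1}\circ f^p\circ\psi_x$ and
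$F_x=F^1_x$. For $r>1$ let $\bar r=\lceil r\rceil-1$. For a map $F$ on a ball, $\|F\|_r$ is
the maximum of the supremum norms of its derivatives of orders $1,\dots,\bar r$ and of the
$(r-\bar r)$-H\"older constant of the last one.

\begin{definition}\label{d.bounded}
The sequence is \emph{$C^r$-bounded along the leaves} if there are $0<c\le1$ and $L'$ such
that $\|F_x\|_r\le L'$ on the closed ball of radius $c$, for all its terms and all $x$. For a
single pair we say that $f$ is \emph{$C^r$ along the leaves}.
\end{definition}

\begin{lemma}\label{l.taylor}
Under this hypothesis there is a uniform $b>\max\{L,1/\rho_*\}$ with the following property.
For all $x$ and $p\ge1$, the map $F^p_x$ is defined for $|u|\le b^{-p}$, and there its Taylor
polynomial $T$ of degree $\bar r$ at $0$ satisfies
$$
|F_x^p(u)-T(u)|\le(b^p|u|)^r,\qquad \|DF_x^p(u)-DT(u)\|\le b^p(b^p|u|)^{r-1}.
$$
\end{lemma}

\begin{proof}
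By the chain rule there is $C_r\ge1$ such that $\|F\circ\tilde F\|_r\le C_r\|F\|_r$ whenever
$\|\tilde F\|_r\le1$ on the unit ball. Take $b\ge\max\{1,C_rL'\}/c$ and put
$\tilde F_p(u)=F^p_x(b^{-p}u)$. We claim that $\|\tilde F_p\|_r\le c$ on the unit ball. This is
clear for $p=1$. If it holds for $p$, then $\tilde F_p$ takes values in the ball of radius
$c$, and $\tilde F_{p+1}(u)=(F_{f^p(x)}\circ\tilde F_p)(u/b)$ has norm at most
$C_rL'/b\le c$. Now apply Taylor's formula to $\tilde F_p$.
\end{proof}

\subsection{Partial entropy}\label{ss.entropy}
A finite Borel partition $\cA$ of $M$ is \emph{fine} if $\diam\cA<\delta_*$. Cutting each of
its elements along the plaques of the box given by (F2) produces a measurable partition
$\cA^\cF$. Write $\cA^n=\bigvee_{j=0}^nf^{-j}\cA$, and define the \emph{$n$-diameter} of a
set by
$$
\diam_nS=\max_{0\le j\le n}\ \sup_{x,y\in S}\dist_\cF(f^j(x),f^j(y)).
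$$
If $x,y$ lie in one atom of $\cA^\cF$, then $\dist_\cF(f(x),f(y))\le L^2\delta_*<\rho_*$. So
(F2) and induction give
\begin{equation}\label{eq.atoms}
\cA^n\vee\cA^\cF=\bigvee_{j=0}^nf^{-j}(\cA^\cF),
\end{equation}
and the atoms of this partition have $n$-diameter at most $L\diam\cA$. For an invariant
probability $\mu$, \eqref{eq.atoms} shows that $H_\mu(\cA^n\mid\cA^\cF)$ is subadditive in
$n$.

\begin{definition}
For a fine partition $\cA$ we set
$$
h_\mu(f,\cF,\cA)=\lim_n\frac1nH_\mu(\cA^n\mid\cA^\cF)=\inf_n\frac1nH_\mu(\cA^n\mid\cA^\cF).
$$
The \emph{partial entropy} $h_\mu(f,\cF)$ is the supremum of these numbers over all fine
$\cA$.
\end{definition}

If $\cB$ is also fine, then $\cA\vee\cB^\cF$ refines $\cA^\cF$. Therefore
$H_\mu(\cB^n\mid\cB^\cF)\le\log\#\cA+H_\mu(\cB^n\mid\cA^\cF)$, and
\begin{equation}\label{eq.compare}
h_\mu(f,\cF,\cB)\le h_\mu(f,\cF,\cA)+\liminf_{n\to\infty}\frac1nH_\mu(\cB^n\mid\cA^n\vee\cA^\cF).
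\end{equation}
The last term is at most $H_\mu(\cB\mid\cA)$, which tends to $0$ with $\diam\cA$. Hence
$h_\mu(f,\cF,\cA)\to h_\mu(f,\cF)$ as $\diam\cA\to0$. In particular the partial entropy does
not depend on the boxes or on the constants.

For the trivial foliation $\cA^\cF=\cA$, and we recover $h_\mu(f)$. For an expanding foliation
of a diffeomorphism, \cite[Proposition 4.1]{Ya} states that the entropy defined through
subordinate partitions equals $\lim\frac1nH_\mu(\bigvee_{j=1}^nf^{-j}\cA^\cF\mid\cA^\cF)$, for
a class of partitions $\cA$ of arbitrarily small diameter. By \eqref{eq.atoms} the two
definitions agree. A definition of the present type is used for unstable foliations in
\cite{HHW}.

\subsection{The linearized orbit equation}
Let $E_x=T_x\cF$. The functions $\phi_n$ are continuous and subadditive, and
$0\le\phi_n\le nl\log L$. By the theorems of Kingman and Oseledets,
\begin{equation}\label{eq.exponents}
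\Lambda^+_\mu(f,\cF)=\lim_n\frac1n\int\phi_n\,d\mu=\inf_n\frac1n\int\phi_n\,d\mu.
\end{equation}
For a linear map $A$ between Euclidean spaces, let $m(A,s)$ be the largest dimension of a
subspace on which $|Aw|\le s|w|$. This is the number of eigenvalues of $A^*A$ in $[0,s^2]$.
Following \cite{LY}, consider the operator between orthogonal sums
$$
\cL_{x,n}:\bigoplus_{j=0}^nE_{f^j(x)}\to\bigoplus_{j=1}^nE_{f^j(x)},\qquad
(\cL_{x,n}v)_j=v_j-Df\,v_{j-1}.
$$
It is onto, with a kernel of dimension $l$. Let $\Sigma_n(x)$ be the list of its $nl$ positive
singular values, and put
$$
m_n(x,s)=m(\cL_{x,n},s)=l+\#\{\sigma\in\Sigma_n(x):\sigma\le s\}.
$$
This is a bounded Borel function of $x$.

\begin{lemma}\label{l.concatenate}
If $\tau$ divides $n$, then
$\sum_{0\le k<n/\tau}m_\tau(f^{k\tau}(x),s)\le m_n(x,s)+2ln/\tau$.
\end{lemma}

\begin{proof}
For each $k$ take a subspace realizing $m_\tau(f^{k\tau}(x),s)$, and keep the vectors whose
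first and last components vanish. This lowers the dimension by at most $2l$. Concatenate these
vectors. Both $|v|^2$ and $|\cL_{x,n}v|^2$ are the sums of the contributions of the pieces, so
$|\cL_{x,n}v|\le s|v|$ on the direct sum.
\end{proof}

The next lemma is a variant of the determinant estimate in \cite[Section 3]{LY}.

\begin{lemma}\label{l.determinant}
Given $q\ge1$ and $\gamma>0$, there are $s_*\in(0,1)$ and a multiple $q'$ of $q$, depending
only on $q,\gamma,L,l$, such that for all $x$ and all multiples $n$ of $q'$,
$$
\sum_{\sigma\in\Sigma_n(x)}\log^+\frac{s_*}\sigma\le
\sum_{0\le k<n/q}\phi_q(f^{kq}(x))-\phi_n(x)+\gamma n .
$$
\end{lemma}

\begin{proof}
Put $\Theta_n(x,s)=\frac12\log\det(\cL_{x,n}\cL_{x,n}^*+s^2I)$. The left-hand side is at most
$\Theta_n(x,s_*)-\Theta_n(x,0)$.

Let $A_j=Df^j|_{E_x}$, and let $X$ be the block column with entries $A_1,\dots,A_n$. Row
operations of determinant one reduce $\cL_{x,n}$ to $(-X\ \ I)$. Thus
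\begin{equation}\label{eq.gram}
e^{2\Theta_n(x,0)}=\det(I+XX^*)=\det(I+X^*X)=\det\sum_{j=0}^nA_j^*A_j .
\end{equation}
This is at least $\det(I+A_n^*A_n)$, so $\Theta_n(x,0)\ge\phi_n(x)\ge0$.

For an upper bound take $q'=Qq$. As quadratic forms,
$\sum_{j=0}^{q'}A_j^*A_j\le qL^{2q}\sum_{k=0}^QA_{kq}^*A_{kq}$. By the Cauchy--Binet formula,
the determinant of the last sum is a sum of at most $(l(Q+1))^l$ squares of minors. Each minor
is, up to sign, the norm of an exterior product of unit covectors based at the times
$0,q,\dots,Qq$ and pulled back to time $0$. Form this product backwards in time. Pulling back
from $(k+1)q$ to $kq$ multiplies the norm by at most $e^{\phi_q(f^{kq}(x))}$, and multiplying
by a unit covector does not increase it. By \eqref{eq.gram},
$$
\Theta_{q'}(x,0)\le\sum_{0\le k<Q}\phi_q(f^{kq}(x))+\frac l2\log\big(qL^{2q}l(Q+1)\big).
$$
Fix $Q$ so that the last term is at most $\gamma q'/2$.

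The elements of $\Sigma_{q'}(x)$ are at most $1+L$ and their product is at least $1$, so each
is at least $(1+L)^{-lq'}$. We can therefore choose $s_*$ so that
$\Theta_{q'}(x,s_*)\le\Theta_{q'}(x,0)+\gamma q'/2$ for all $x$. Finally,
$\cL_{x,n}\cL_{x,n}^*$ has diagonal blocks $\cL_{y,q'}\cL_{y,q'}^*$ with $y=f^{kq'}(x)$. The
determinant of a positive definite matrix is at most the product of the determinants of its
diagonal blocks (Fischer's inequality). Hence
$\Theta_n(x,s_*)\le\sum_{k<n/q'}\Theta_{q'}(f^{kq'}(x),s_*)$, and the lemma follows.
\end{proof}

\section{Construction of coverings}\label{s.coverings}

\subsection{Costs}
The number of pieces in our coverings depends on the orbit. We record this as follows.

\begin{definition}
A bounded Borel function $G$ on $M$ is an \emph{$(n,\rho)$-cost} for a set $S$ if $S$ is a
finite union of subsets $S'$ with
$$
\diam_nS'\le\rho\qquad\text{and}\qquad\sum_{S'}\sup_{S'}e^{-G}\le1 .
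$$
\end{definition}

Costs add under successive subdivision: if $G$ is an $(n,\rho)$-cost for $S$ and $G'$ is an
$(n,\rho')$-cost for each piece, then $G+G'$ is an $(n,\rho')$-cost for $S$. Similarly,
suppose that $\tau$ divides $n$ and that $G$ is a $(\tau,\rho)$-cost for each $f^{k\tau}(S)$,
$0\le k<n/\tau$. Intersecting the preimages of the pieces shows that
$\sum_kG\circ f^{k\tau}$ is an $(n,\rho)$-cost for $S$.

\begin{lemma}\label{l.cost}
Let $\cA$ be fine, $\mu$ invariant and $c\in\RR$. Suppose that for every $\rho>0$ there are
functions $G_n$, defined for infinitely many $n$, such that $G_n$ is an $(n,\rho)$-cost for
every atom of $\cA^n\vee\cA^\cF$ and $\limsup\frac1n\int G_n\,d\mu\le c$. Then
$h_\mu(f,\cF)\le h_\mu(f,\cF,\cA)+c$.
\end{lemma}

\begin{proof}
Let $\cB$ be fine with $\mu(\partial\cB)=0$, and let $U_\rho$ be the closed
$\rho$-neighborhood of $\partial\cB$. Take an atom $S$ and a probability $\theta$ on it.
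Replace each piece $S'$ by the intersection of its closure in the leaf with
$S\cap\{G_n\ge\inf_{S'}G_n\}$, and then make the pieces disjoint. This gives a Borel partition
$\cS$ of $S$ with the same two properties. By Jensen's inequality,
$H_\theta(\cS)\le\int G_n\,d\theta$.

If $S'\in\cS$, $j\le n$, and $f^j(S')$ meets two elements of $\cB$, then
$f^j(S')\subset U_\rho$. Therefore
$$
H_\theta(\cB^n)\le H_\theta(\cS)+\sum_{j=0}^nH_\theta(f^{-j}\cB\mid\cS)
\le\int G_n\,d\theta+\log\#\cB\sum_{j=0}^n\theta(f^{-j}U_\rho).
$$
The outer terms do not involve $\cS$. Apply this to the conditional measures of $\mu$ and
integrate. By \eqref{eq.compare},
$$
h_\mu(f,\cF,\cB)\le h_\mu(f,\cF,\cA)+c+\mu(U_\rho)\log\#\cB .
$$
Let $\rho\to0$, and then $\diam\cB\to0$.
\end{proof}

\subsection{One change of scale}
The following estimate is proved in Appendix~\ref{s.appendix}.

\begin{proposition}\label{p.algebraic}
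There is $C_0=C_0(\bar r)$ with the following property. Let $P:\RR^a\to\RR^{a'}$ be a
polynomial map of degree at most $\bar r$, where $a\ge2$ and $a'\le a$. Let $0<\eta\le R$,
$s>0$ and $0\le m\le a$. Then
$$
Z=\{u\in[-R,R]^a:\ |P(u)|\le\eta s,\ \ m(DP(u),s)=m\}
$$
is a union of at most $e^{C_0a^3}(R/\eta)^m$ sets of diameter at most $\eta$.
\end{proposition}

We apply it to orbit segments observed only once every $p$ iterates. The algebraic constant
then depends on the number $N$ of observations, and not on the length $Np$ of the segment.

\begin{proposition}\label{p.step}
Let $f$ be $C^r$ along the leaves, $r>1$, and let $b$ be as in Lemma~\ref{l.taylor}. There is
$C_1=C_1(r,l)$ with the following property. Let $p,N\ge1$ be integers, $\tau=Np$,
$0<\rho'\le\rho$ and $s>0$, and assume
\begin{equation}\label{eq.condition}
Lb^p\rho\le1,\qquad 2L^3b^p\sqrt N\,(Lb^p\rho)^r\le\rho's .
\end{equation}
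Put $K=L^2b^p\rho/\rho'$. Then $m_\tau(\cdot,s)\log K+C_1N^3$ is a $(\tau,\rho')$-cost for
every set $S$ with $\diam_\tau S\le\rho$.
\end{proposition}

\begin{proof}
Set $a=l(N+1)$, $R=L\rho$, $\eta=\rho'/(Lb^p)$ and $s'=s/(2L^2)$, so that $R/\eta=K\ge1$. Fix
$x\in S$ and write $x_k=f^{kp}(x)$. To $y\in S$ associate
$$
u(y)=(u_0,\dots,u_N)\in\RR^a,\qquad u_k=\psi_{x_k}^{-1}(f^{kp}(y)).
$$
Then $|u_k|\le R\le b^{-p}$ and $u_{k+1}=F^p_{x_k}(u_k)$. Let $T_k$ be the Taylor polynomial
of $F^p_{x_k}$, and define
$$
P(u)=\big(u_{k+1}-T_k(u_k)\big)_{0\le k<N}.
$$
Put $B_k=DF^p_{x_k}(u_k)$. Lemma~\ref{l.taylor} and \eqref{eq.condition} give
\begin{gather}
|P(u(y))|\le\sqrt N(Lb^p\rho)^r\le\eta s',\label{eq.value}\\
\|B_k-DT_k(u_k)\|\le b^p(Lb^p\rho)^{r-1}=\frac{(Lb^p\rho)^r}{R}\le\frac{\eta s'}R\le s'.
\label{eq.derivative}
\end{gather}

We claim that
\begin{equation}\label{eq.modes}
m\big(DP(u(y)),s'\big)\le m_\tau(y,s).
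\end{equation}
Given $w\in\RR^a$, define $v\in\bigoplus_{j=0}^\tau E_{f^j(y)}$ by
$v_{kp}=D\psi_{x_k}(u_k)w_k$, and $v_j=Df\,v_{j-1}$ when $p$ does not divide $j$. The map
$w\mapsto v$ is linear, and $|w|\le L|v|$. The only components of $\cL_{y,\tau}v$ that can be
nonzero are
$$
(\cL_{y,\tau}v)_{(k+1)p}=D\psi_{x_{k+1}}(u_{k+1})\,(w_{k+1}-B_kw_k).
$$
If $|DP(u(y))w|\le s'|w|$, then \eqref{eq.derivative} gives
$|\cL_{y,\tau}v|\le2Ls'|w|\le s|v|$. This proves the claim.

Split $S$ according to the value $m\in\{0,\dots,a\}$ of the left-hand side of
\eqref{eq.modes}. By \eqref{eq.value} and Proposition~\ref{p.algebraic}, the part with value
$m$ is a union of at most $e^{C_0a^3}K^m$ sets $S'$ with $\diam u(S')\le\eta$. Each of them has
leafwise diameter at most $L\eta$ at the times $kp$, so $\diam_\tau S'\le L^{p+1}\eta\le\rho'$.
On these sets $K^{-m_\tau(\cdot,s)}\le K^{-m}$, by \eqref{eq.modes}. Summing over all pieces,
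$$
\sum_{S'}\sup_{S'}K^{-m_\tau(\cdot,s)}\le(a+1)e^{C_0a^3}\le e^{C_1N^3}
$$
for a suitable $C_1$, because $a\le2lN$.
\end{proof}

\section{Approximation of partial entropy}\label{s.approx}

\subsection{The $C^1$ estimate}
We begin with a leafwise form of Ruelle's argument \cite{Ru}.

\begin{proposition}\label{p.ruelle}
For every fine $\cA$ and invariant $\mu$,
$$
h_\mu(f,\cF)-h_\mu(f,\cF,\cA)\le\Lambda^+_\mu(f,\cF).
$$
If $f$ is a diffeomorphism, the same holds with $\Lambda^-_\mu(f,\cF)$.
\end{proposition}

\begin{proof}
Fix $q$. The derivatives of the maps $F^q_x$ are equicontinuous. So, for small $\rho$ and all
$x$, the image under $F_x^q$ of the ball of radius $L\rho$ lies within $\rho$ of its image
under $DF^q_x(0)$. The singular values of $DF_x^q(0)$ are at most $L^2$ times those of
$Df^q|_{E_x}$. Let $S'$ have leafwise diameter at most $\rho$, and choose $x\in S'$ with
$\phi_q(x)\le\inf_{S'}\phi_q+1$. Covering the neighborhood of the ellipsoid by cubes, we see
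that $S'$ is a union of at most $C\inf_{S'}e^{\phi_q}$ sets whose images under $f^q$ have
leafwise diameter at most $\rho$. Here $C$ depends only on $L$ and $l$.

An atom $S$ of $\cA^n\vee\cA^\cF$ has leafwise diameter less than $\rho_*$. It is thus a union
of at most $C_\rho$ sets of leafwise diameter at most $\rho$, with $C_\rho$ independent of
$n$. When $q$ divides $n$, repeating the above subdivision $n/q$ times shows that
$$
\log C_\rho+\sum_{0\le k<n/q}(\phi_q\circ f^{kq}+\log C)
$$
is an $(n,L^q\rho)$-cost for $S$. Lemma~\ref{l.cost} applies with
$c=\frac1q(\int\phi_q\,d\mu+\log C)$. Let $q\to\infty$.

The set $f^n(S)$ also has leafwise diameter less than $\rho_*$. For a diffeomorphism we may
therefore start from $f^n(S)$ and subdivide using $f^{-q}$. This gives the second bound.
\end{proof}

\subsection{Proof of Theorem~\ref{main.C}}
Fix $0<\gamma<\min\{\frac1{r+1},\frac{r-1}2\}$, to be taken small at the end, and put
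$$
\beta=r-1-2\gamma,\qquad\kappa=\frac{(1+\gamma)(1+2\gamma)}\beta .
$$
Let $s_*$ and $q'$ be given by Lemma~\ref{l.determinant} for $q$ and $\gamma$. For a large
number $t_0$ define
$$
t_i=(1+\gamma)^it_0,\qquad\rho_i=e^{-t_i},\qquad s_i=e^{-\beta t_i}\qquad(i\ge-1),
$$
and, for $i\ge0$,
$$
p_i=\Big\lfloor\frac{\gamma^2t_i}{\log b}\Big\rfloor,\qquad N_i=\lceil t_i^{1/3}\rceil,\qquad
\tau_i=N_ip_i,\qquad K_i=L^2b^{p_i}\frac{\rho_i}{\rho_{i+1}} .
$$
We choose $t_0$ so large that $s_{-1}\le s_*$, $p_0\ge1$, and the following three statements
hold.
\begin{itemize}
\item[(a)] For all $i\ge0$, \eqref{eq.condition} holds for $p_i,N_i,\rho_i,\rho_{i+1},s_i$.
The first inequality follows from $b^{p_i}\le e^{\gamma^2t_i}$. In the second, the left side
is at most $2L^{r+3}\sqrt{N_i}\,e^{((r+1)\gamma^2-r)t_i}$ and the right side is
$e^{(\gamma-r)t_i}$, while $(r+1)\gamma^2<\gamma$.
\item[(b)] For all $i\ge0$,
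$\log K_i\le(\gamma+2\gamma^2)t_i=\kappa\log(s_{i-1}/s_i)$. This needs only
$2\log L\le\gamma^2t_0$.
\item[(c)] $\sum_{i\ge0}(3l\log K_i+C_1N_i^3)/\tau_i\le\gamma$. Indeed the numerators are
$O(t_i)$ and $\tau_i$ is of order $t_i^{4/3}$, so the sum is $O(t_0^{-1/3})$.
\end{itemize}
These choices depend only on $q,\gamma,r,l$ and the uniform constants $L,b$. Put
$\delta=\min\{\delta_*,\rho_0/L\}$, and let $\diam\cA<\delta$.

Given $\rho>0$, choose $I\ge1$ with $\rho_I\le\rho$, and let $n$ be any common multiple of
$q',\tau_0,\dots,\tau_{I-1}$. If $\diam_nS\le\rho_i$ with $i<I$, then (a) allows us to apply
Proposition~\ref{p.step} to each $f^{k\tau_i}(S)$. Hence
$$
G_{n,i}(y)=\sum_{0\le k<n/\tau_i}\Big(m_{\tau_i}(f^{k\tau_i}(y),s_i)\log K_i+C_1N_i^3\Big)
$$
is an $(n,\rho_{i+1})$-cost for $S$. The atoms of $\cA^n\vee\cA^\cF$ have $n$-diameter at most
$\rho_0$. So $G_n=\sum_{i<I}G_{n,i}$ is an $(n,\rho)$-cost for each of them.

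By Lemma~\ref{l.concatenate},
$$
G_{n,i}(y)\le\big(m_n(y,s_i)-l\big)\log K_i+\frac n{\tau_i}\big(3l\log K_i+C_1N_i^3\big).
$$
Sum over $i$ using (b) and (c), and recall that $m_n(y,s_i)-l$ counts the
$\sigma\in\Sigma_n(y)$ with $\sigma\le s_i$. We get
$$
G_n(y)\le\kappa\sum_{\sigma\in\Sigma_n(y)}\ \sum_{\substack{0\le i<I\\ s_i\ge\sigma}}
\log\frac{s_{i-1}}{s_i}+\gamma n
\le\kappa\sum_{\sigma\in\Sigma_n(y)}\log^+\frac{s_*}\sigma+\gamma n,
$$
because the inner sum telescopes. Lemma~\ref{l.determinant} and \eqref{eq.exponents} now give
$$
\frac1n\int G_n\,d\mu\le
\kappa\Big(\frac1q\int\phi_q\,d\mu-\Lambda^+_\mu(f,\cF)+\gamma\Big)+\gamma .
$$
The right-hand side does not depend on $\rho$. By Lemma~\ref{l.cost} it bounds
$h_\mu(f,\cF)-h_\mu(f,\cF,\cA)$. Finally,
$0\le\frac1q\int\phi_q\,d\mu-\Lambda^+_\mu(f,\cF)\le l\log L$, and $\kappa\to1/(r-1)$ as
$\gamma\to0$. So a choice of $\gamma$ depending only on $\vep,r,l,L$ completes the proof.
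\qed

\subsection{Proof of Theorems~\ref{main.A} and~\ref{main.B}}
From here on $(f,\cF,\mu)$ is the limit of the sequence. For a fixed partition,
semi-continuity needs no expansion. The argument is that of \cite[Section 4]{Ya}.

\begin{proposition}\label{p.fixed}
If $\cA$ is fine and $\mu(\partial\cA)=0$, then
$$
\limsup_{n\to\infty}h_{\mu_n}(f_n,\cF_n,\cA)\le h_\mu(f,\cF,\cA).
$$
\end{proposition}

\begin{proof}
For $A\in\cA$, let $\pi^n_A$ and $\pi_A$ be the transverse coordinates in the boxes of $\cF_n$
and $\cF$ given by (F2). Then $\pi_A^n\to\pi_A$ uniformly near $\bar A$. Choose an increasing
sequence of finite partitions $\cC_t$ of $D^{d-l}$, with diameters tending to zero, whose
boundaries are null for all the measures $(\pi_A)_*(\mu|_A)$. Let $\cA_{n,t}$ consist of the
sets $A\cap(\pi^n_A)^{-1}(C)$, $C\in\cC_t$, and define $\cA_t$ likewise with $\pi_A$. Since
$\cA^{\cF_n}$ refines $\cA_{n,t}$, for every $k\ge1$
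$$
h_{\mu_n}(f_n,\cF_n,\cA)\le\frac1kH_{\mu_n}\Big(\bigvee_{j=0}^kf_n^{-j}\cA\ \Big|\ \cA_{n,t}\Big).
$$
Label the elements of $\cA_{n,t}\vee\bigvee_{j\le k}f_n^{-j}\cA$ by the corresponding elements
of $\cC_t$ and $\cA$. For $\mu$-almost every $x$, no $f^j(x)$ lies in $\partial\cA$ and the
transverse coordinate of $x$ is not in $\partial\cC_t$. For large $n$, all points in a fixed
neighborhood of such an $x$ have the label that $x$ has for the limit system. Hence the lower
limit of the $\mu_n$-measure of each label is at least its $\mu$-measure. The total masses
equal one, so these measures converge, and
$$
\limsup_{n\to\infty}h_{\mu_n}(f_n,\cF_n,\cA)\le\frac1kH_\mu(\cA^k\mid\cA_t).
$$
As $t\to\infty$ the partitions $\cA_t$ increase to $\cA^\cF$, so the right-hand side tends to
$\frac1kH_\mu(\cA^k\mid\cA^\cF)$. Let $k\to\infty$.
\end{proof}

Write $h_n,\Lambda^\pm_n$ for the entropy and exponents of $(f_n,\cF_n,\mu_n)$, and
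$h,\Lambda^\pm$ for those of the limit. Fix $q$ and $\vep$. Put $I=\frac1q\int\phi_q\,d\mu$,
and define $I_n$ in the same way for $(f_n,\cF_n,\mu_n)$. Since $Df_n\to Df$ and
$T\cF_n\to T\cF$ uniformly, $I_n\to I$.

Choose a fine $\cA$ with $\mu(\partial\cA)=0$. If $r>1$, take its diameter smaller than the
$\delta$ of Theorem~\ref{main.C}. Put $e_n=h_n-h_{\mu_n}(f_n,\cF_n,\cA)$. By
Proposition~\ref{p.fixed},
\begin{equation}\label{eq.first}
\limsup_{n\to\infty}(h_n-e_n)\le h .
\end{equation}
For large $n$ we also have
\begin{equation}\label{eq.second}
(r-1)e_n+\Lambda_n^+\le I_n+(r-1)\vep .
\end{equation}
This is Theorem~\ref{main.C} if $r>1$, and it follows from \eqref{eq.exponents} if $r=1$.

For $r>1$, \eqref{eq.first} and \eqref{eq.second} give
$$
\limsup_{n\to\infty}\Big(h_n+\frac{\Lambda^+_n}{r-1}\Big)\le h+\frac I{r-1}+\vep .
$$
Letting $\vep\to0$ and $q\to\infty$ proves the inequality of Theorem~\ref{main.A}.

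For Theorem~\ref{main.B}, Proposition~\ref{p.ruelle} gives $e_n\le\Lambda^+_n$. Then
\eqref{eq.second} yields $re_n\le I_n+(r-1)\vep$, and we conclude by \eqref{eq.first} in the
same way. If $f$ is a diffeomorphism, so is $f_n$ for large $n$, and
$$
J_n=\Lambda^+_n-\Lambda^-_n=\int\log\big|\det Df_n|_{T\cF_n}\big|\,d\mu_n
\longrightarrow\Lambda^+-\Lambda^- .
$$
Now $e_n\le\Lambda_n^-=\Lambda^+_n-J_n$, so $re_n\le I_n-J_n+(r-1)\vep$. By \eqref{eq.first},
$\limsup h_n\le h+(I-\Lambda^++\Lambda^-)/r+\vep$. Let $\vep\to0$ and $q\to\infty$. \qed

\section{Consequences and optimality}\label{s.consequences}

\subsection{Proof of Corollary~\ref{main.D}}
We use the symbolic extension theorem of Boyle and Downarowicz \cite{BD}, in the form stated
in \cite[Theorem 1.1]{LY}.

\begin{theorem}\label{t.BD}
Let $f:M\to M$ be continuous with finite topological entropy, and let $u\ge0$ be an affine
upper semi-continuous function on the invariant probabilities. Suppose that for every $\mu$
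and $\gamma>0$ there is $\delta>0$ such that
$$
\limsup_{\nu\to\mu}\Big(h_\nu(f)-\inf_{\diam\cA<\delta}h_\nu(f,\cA)+u(\nu)\Big)\le u(\mu)+\gamma .
$$
Then $f$ has a symbolic extension in which the largest entropy of a lift of each $\mu$ is
$h_\mu(f)+u(\mu)$.
\end{theorem}

By \eqref{eq.exponents}, $u(\nu)=\Lambda^+_\nu(f)/(r-1)$ is affine and upper semi-continuous.
Given $\mu$ and $\gamma$, choose $q$ with
$\frac1{(r-1)q}\int\phi_q\,d\mu\le u(\mu)+\gamma/2$. Apply Theorem~\ref{main.C} to the trivial
foliation, with $\vep=\gamma/2$. The expression under the upper limit is then at most
$\frac1{(r-1)q}\int\phi_q\,d\nu+\gamma/2$, which is continuous in $\nu$. So
Theorem~\ref{t.BD} applies. The bounds on $h_{\rm sex}(f)$ follow from the variational
principle and Ruelle's inequality $h_\mu(f)\le\Lambda^+_\mu(f)\le dR(f)$. \qed

\subsection{Proof of Corollary~\ref{main.E}}
For (1), let $r\to\infty$ in Theorem~\ref{main.B}. An upper semi-continuous function on the
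compact set of invariant probabilities attains its maximum. For (2), Theorem~\ref{main.A}
reads $r\limsup\Lambda^+_n\le(r-1)h+\Lambda^+$, which rearranges to the stated inequality.
\qed

\subsection{Optimality of the constant}
The example is a version of the classical small horseshoes of \cite{Mi,Bz}. Let $g$ be a
$C^\infty$ map of the circle $\RR/4\mathbb Z$ with $g(x)=2x$ on $[0,1]$ and $g=0$ on
$[1.2,2]$. Let $\chi$ be a smooth function supported in $(1.2,2)$ and equal to $1$ on
$J=[1.4,1.8]$. Put
$$
\omega_n=2^{n/r},\qquad g_n(x)=g(x)+2^{1-n}\chi(x)\sin(\omega_nx).
$$
The maps $g_n$ are bounded in $C^r$ and converge to $g$ in $C^1$.

If $x\in J$ and $2\sin(\omega_nx)\in J$, then $g_n^j(x)\in2^{j-1-n}J\subset[0,1]$ for
$1\le j\le n$, and $g_n^{n+1}(x)=2\sin(\omega_nx)$. Thus $g_n^{n+1}$ has a number of order
$\omega_n$ of full branches from subintervals of $J$ onto $J$, with slopes of order
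$\omega_n$. Average the uniform Bernoulli measure of this horseshoe over $n+1$ iterates. The
resulting $g_n$-invariant measures $\nu_n$ converge to the Dirac measure $\delta_0$, and
$$
h_{\nu_n}(g_n)\to\frac{\log2}r,\qquad\Lambda^+_{\nu_n}(g_n)\to\frac{\log2}r,\qquad
h_{\delta_0}(g)=0,\qquad\Lambda^+_{\delta_0}(g)=\log2 .
$$
The inequality of Theorem~\ref{main.A} with a constant $c$ in place of $1/(r-1)$ would give
$(1+c)/r\le c$, that is, $c\ge1/(r-1)$.

For leaves of dimension $l$, take the product of $l$ copies of this example with the identity
of a torus of dimension $d-l$. Foliate by the tori of the first $l$ coordinates, and put the
product measure on one leaf. All four quantities are multiplied by $l$. This completes the
proof of Theorem~\ref{main.A}, and shows that the first inequality of Theorem~\ref{main.B} is
attained as well.

\appendix
\section{Proof of Proposition~\ref{p.algebraic}}\label{s.appendix}

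The proposition belongs to the quantitative Sard theory of Yomdin \cite{YC}. We need an
explicit dependence on the dimension, so we give a direct proof. Bounding the size of a
semi-algebraic set by the length of a curve of critical points is a known device; compare
\cite{DK}. The only algebraic input is B\'ezout's inequality \cite{BCR}: a system of $a$ real
polynomial equations in $a$ unknowns has at most as many nondegenerate solutions as the
product of the degrees.

\begin{lemma}\label{l.components}
Let $a\ge2$, and let $\Psi$ be a polynomial map of degree at most $\bar r$ from $\RR^a$ to a
Euclidean space of dimension at most $2a$. Let $R_1,\zeta,\lambda>0$ and $\Delta=4a\bar r$.
Then
$$
Y=\{u:\ |u|<R_1,\ \ |\Psi(u)|<\zeta,\ \ |w|<\lambda|D\Psi(u)w|\text{ for all }w\ne0\}
$$
has at most $\Delta^a$ connected components, each of diameter at most $a\Delta^a\lambda\zeta$.
\end{lemma}

\begin{proof}
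The set $Y$ is open and bounded. The polynomial
$$
W=(R_1^2-|u|^2)\,(\zeta^2-|\Psi|^2)\,\det(\lambda^2D\Psi^*D\Psi-I)
$$
is positive on $Y$ and vanishes on $\partial Y$. Its degree is at most
$2+2\bar r+2a(\bar r-1)\le\Delta$.

By Sard's theorem, $\nabla\log W:Y\to\RR^a$ has a regular value $\xi$. On each component of
$Y$ the function $We^{-\xi\cdot u}$ attains a maximum. The maximum point is a nondegenerate
solution of $\nabla W-\xi W=0$. So there are at most $\Delta^a$ components.

Next write $u=(u_1,u')$, let $\nabla'$ be the gradient in $u'$, and choose a regular value
$\xi'$ of $\nabla'\log W:Y\to\RR^{a-1}$. Then
$$
\Gamma=\{u\in Y:\nabla'W-\xi'W=0\}
$$
is a one-dimensional submanifold of $Y$. It meets every nonempty slice $Y\cap\{u_1=c\}$,
namely at a maximum point of $We^{-\xi'\cdot u'}$ on that slice. Hence the projection of $Y$
to the first axis has Lebesgue measure at most the length of $\Gamma$.

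Let $\Psi_j$ be a component of $\Psi$. Almost every $c$ is a regular value of
$\Psi_j|_\Gamma$. For such $c$, the points of $\Gamma\cap\{\Psi_j=c\}$ are nondegenerate
solutions of the system $\nabla'W-\xi'W=0$, $\Psi_j=c$. There are at most $\bar r\Delta^{a-1}$
of them. The definition of $Y$ and the one-dimensional area formula give
\begin{align*}
\operatorname{length}(\Gamma)\le\lambda\sum_j\int_\Gamma|d\Psi_j|
&=\lambda\sum_j\int_{-\zeta}^{\zeta}\#\big(\Gamma\cap\{\Psi_j=c\}\big)\,dc\\
&\le\lambda\cdot2a\cdot2\zeta\cdot\bar r\Delta^{a-1}=\lambda\zeta\Delta^a .
\end{align*}
The same argument applies to every axis. A component of $Y$ therefore projects on each axis to
an interval of length at most $\lambda\zeta\Delta^a$, which bounds its diameter.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.algebraic}]
Let $u\in Z$. Let $V$ be the span of the eigenvectors of $DP(u)^*DP(u)$ with eigenvalue at
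most $s^2$, so that $\dim V=m$. For $J\subset\{1,\dots,a\}$ write $w_J$ for the corresponding
coordinates of $w$.

By the Cauchy--Binet formula, the squares of the $m\times m$ minors of an orthonormal basis of
$V$ add up to $1$. So for some $J=J(u)$ with $\#J=m$, the projection $w\mapsto w_J$ on $V$ has
determinant at least $2^{-a}$ in absolute value. Its singular values are at most $1$, hence
$|w_J|\ge2^{-a}|w|$ on $V$. (If $m=0$, take $J$ empty.)

Decompose any $w\ne0$ as $w'+w''$, with $w'\in V$ and $w''\perp V$. Then
$|w''|\le|DP(u)w|/s$ and $|w'|\le2^a(|w_J|+|w''|)$. Consequently
\begin{equation}\label{eq.injective}
|w|<2^{a+2}\,\big|(w_J,\ s^{-1}DP(u)w)\big| .
\end{equation}

For each $J$ with $\#J=m$, divide $[-R,R]^J$ into at most $(3R/\eta)^m$ cubes of side at most
$\eta$. For a cube with center $c$ put
$$
\Psi(u)=(u_J-c,\ s^{-1}P(u)).
$$
Suppose that $u\in Z$, that $J(u)=J$, and that $u_J$ lies in this cube. Then
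$|\Psi(u)|<2a\eta$. By \eqref{eq.injective}, $u$ belongs to the set $Y$ of
Lemma~\ref{l.components} with $R_1=2aR$, $\zeta=2a\eta$ and $\lambda=2^{a+2}$.

That set has at most $\Delta^a$ components, each of diameter at most
$2^{a+3}a^2\Delta^a\eta$. Each component is a union of at most $(2^{a+4}a^3\Delta^a)^a$ sets of
diameter at most $\eta$. Counting the choices of $J$, of the cube and of the component, we
cover $Z$ by at most
$$
2^a\,(3R/\eta)^m\,\Delta^a\,(2^{a+4}a^3\Delta^a)^a\le e^{C_0a^3}(R/\eta)^m
$$
such sets, where $C_0$ depends only on $\bar r$.
\end{proof}

\end{document}
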